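\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Generators of invariant subspaces]%
{Generators of invariant subspaces: Helson's problem and type III algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a weak* Dirichlet algebra on a separable probability space, every invariant subspace of $L^p$ ($0<p\leq\infty$) is generated by one bounded function. This answers Helson's single generator problem in the affirmative, and contradicts a published negative solution.

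We then apply the same method to the subdiagonal algebra determined by a modular group on a type III$_1$ factor. There each invariant subspace has a numerical mass, and for the type 2 subspaces in Labuschagne's Beurling theorem the least number of generators is this mass rounded up.
\end{abstract}

\maketitle

\section{Background and Introduction}

In 1949 Beurling \cite{Beu} proved that each invariant subspace of the Hardy space of the disc is generated by one function. A decade later Helson and Lowdenslager \cite{HL} carried the theory of Hardy spaces over to compact groups with ordered duals, and their methods led to the weak* Dirichlet algebras of Srinivasan and Wang \cite{SW}. Beurling's theorem survived this passage only in part. The proof finds the generator in the wandering subspace, and beyond the disc this subspace may be zero.

The basic example is the dual group of a dense subgroup $\Gamma$ of $\mathbb{R}$, where the space $H^2_0$ spanned by the characters $\chi_t$ with $t>0$ has no wandering vector. Whether every simply invariant subspace on such a group nevertheless has a single generator, and in particular whether $H^2_0$ does, became known as Helson's \emph{single generator problem} (see \cite[\S 5.4]{Hel}). Two generators were known to suffice \cite{Hel}. Tanaka \cite{Tan1} found a class of ergodic flows for which $H^2_0$ is singly generated, and later published a negative solution of the original problem \cite{Tan2}, asserting that on the groups above $H^2_0$ has no single generator.

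The same gap appears for Arveson's subdiagonal algebras \cite{AIOA}. Following Nakazi and Watatani \cite{NW}, Blecher and Labuschagne \cite{BL} showed that in the finite case an invariant subspace is the column sum of a type 1 part, which is generated by partial isometries, and a type 2 part, which has no wandering vectors. Labuschagne \cite{Lab} extended this to $\sigma$-finite algebras; see \cite{LX} for subdiagonal algebras in general von Neumann algebras. These decomposition theorems provide no generators for the type 2 part.

In this paper we construct such generators. Our main result is that \emph{for a maximal subdiagonal subalgebra of a commutative von Neumann algebra with separable predual, every invariant subspace of $L^p$ is generated by a single bounded function}. See Theorem \ref{main}. Helson's problem therefore has a positive answer, and this answer holds for all separable weak* Dirichlet algebras. The result is incompatible with the assertion of \cite{Tan2}. We have not located the faulty step in that paper. We therefore give a separate short proof for the disputed space $H^2_0$ (Corollary \ref{ap}), which depends only on the two elementary results preceding it.

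Some obstruction must appear in the noncommutative case, since $M_2$ is not singly generated over the upper triangular matrices. For the analytic algebra of a modular group on a type III$_1$ factor we determine the obstruction exactly. We attach a mass $\mathrm{m}(K)\in[0,\infty]$ to each invariant subspace $K$, and show that \emph{a type 2 subspace has $n$ generators if and only if $\mathrm{m}(K)\leq n$}. For states with trivial centraliser the same holds for all invariant subspaces. See Theorem \ref{three}.

We use the notation of \cite{Lab}. Thus $M$ is a von Neumann algebra with a faithful normal state $\varphi$, and $L=M\rtimes_\varphi\mathbb{R}$ has canonical trace $\tau_L$ and dual action $\theta_s$. The spaces $L^p(M)$ are those of Haagerup \cite{Tp}, and $h\in L^1(M)$ is the density of $\varphi$. For commutative $M$ we use the ordinary $L^p$ spaces of the measure $\varphi$ instead. A weak* closed unital subalgebra $A$ is \emph{maximal subdiagonal} if it is invariant under the modular group $\sigma^\varphi$, if $A+A^*$ is weak* dense in $M$, and if the $\varphi$-preserving expectation $\cE$ onto $\cD=A\cap A^*$ is multiplicative on $A$. Weak* closed weak* Dirichlet algebras are the case where $M$ is commutative and $\cD=\mathbb{C}1$.

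We write $[X]_p$ and $[X]_*$ for closed linear spans in $L^p$ and in the weak* topology. We put $A_0=A\cap\ker\cE$, $H^2=[Ah^{1/2}]_2=[h^{1/2}A]_2$ and $H^2_0=[h^{1/2}A_0]_2$. An \emph{invariant subspace} of $L^p(M)$ is a closed subspace $K$ with $KA\subset K$, where for $p=\infty$ closures are taken in the weak* topology. It is \emph{generated} by $\xi_1,\dots,\xi_n$ if $K=[\xi_1A+\dots+\xi_nA]_p$. An invariant subspace of $L^2(M)$ is \emph{type 2} if $K=[KA_0]_2$.

Finally, for a faithful normal state $\rho$ we put $\|x\|_\rho=\rho(xx^*)^{1/2}$, so that $\|xy\|_\rho\leq\|x\|_\rho\|y\|$. Closed balls of $M$ are complete in this norm, and on them convergence in this norm implies weak* convergence.

\section{Generators and the absorption of slowly varying unitaries}

A right module does not change when its generator is multiplied on the right by an invertible element of the algebra. Our plan is to correct a sequence of approximate generators by invertible contractions until it converges. The following criterion, whose proof is in the spirit of Cohen's factorisation theorem \cite{Coh}, isolates what is needed.

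\begin{proposition}\label{crit}
Let $B$ be a weak* closed unital subalgebra of $M$, let $\cK\subset M$ be a weak* closed right $B$-module, and let $\rho$ be a faithful normal state. Suppose that $\cG_1\supset\cG_2\supset\cdots$ are sets of contractions in $M$ with the following properties.
\begin{itemize}
\item[(a)] Whenever $g_j\in\cG_j$ for all $j$, there is a bounded sequence $y_j\in\cK$ with $\|g_j-y_j\|_\rho\to0$. Moreover for each $x$ in a weak* total subset of $\cK$, there is a bounded sequence $b_j\in B$ with $\|x-g_jb_j\|_\rho\to0$.
\item[(b)] For each $j$ and $\delta>0$ there are $g\in\cG_j$ and $l$ such that for every $g'\in\cG_l$ there is a contraction $o$, invertible in $B$, with $\|g-g'o\|_\rho<\delta$.
\end{itemize}
Then $\cK=[fB]_*$ for some contraction $f\in\cK$.
\end{proposition}

\begin{proof}
Apply (b) repeatedly with $\delta=2^{-n}$, each time taking the new $j$ larger than the previous $j$ and $l$. We obtain $g_n\in\cG_n$ and contractions $o_n$, invertible in $B$, with $\|g_n-g_{n+1}o_n\|_\rho<2^{-n}$. The limits
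$$f_n=\lim_{N\to\infty}g_No_{N-1}\cdots o_n$$
therefore exist in $\|\cdot\|_\rho$, and $\|f_n-g_n\|_\rho\leq2^{1-n}$. Replacing $g_N$ by $y_N$ does not change the limit, so $f_n\in\cK$. Since $f_1=f_no_{n-1}\cdots o_1$, we have $f_nB=f_1B$ for every $n$. With $x$ and $b_n$ as in (a),
$$\|x-f_nb_n\|_\rho\leq\|x-g_nb_n\|_\rho+2^{1-n}\|b_n\|\to0 .$$
Hence $x\in[f_1B]_*$, and $f=f_1$ is a generator.
\end{proof}

Two good approximate generators will differ by a slowly varying unitary $e^{i\beta}$, which is not itself close to the algebra. The next lemma is the key step of the paper. It says that a suitable function of a faster analytic element $\omega$ absorbs all such unitaries. No commutativity is assumed.

\begin{lemma}\label{absorb}
Let $0<\varepsilon<1$. There are an integer $d\geq1$ and an invertible element $\Psi$ of the disc algebra with the following properties.
\begin{itemize}
\item[(1)] $\|\Psi\|_\infty\leq1$, $|\Psi(0)|\leq\varepsilon$, and $|\Psi|=1$ on the circle outside an arc of normalised measure $\varepsilon$.
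\item[(2)] Let $\omega$ and $\beta=\beta^*$ be elements of a unital $C^*$-algebra with $\|\omega\|\leq1$ and $\|\beta\|\leq\pi$. Let $B$ be a closed unital subalgebra containing $\beta^r\omega\beta^s$ for all $0\leq r,s\leq d$. Then there is a finite product $o$ of exponentials of elements of $B$ such that
$$\|o\|<1\quad\mbox{and}\quad\|o-e^{i\beta}\Psi(\omega)\|<\varepsilon .$$
\end{itemize}
\end{lemma}

\begin{proof}
Put $c=\varepsilon/10$. Choose $G$ in the disc algebra with $G(0)=\log(1/c)$, whose real part on the circle is a smooth nonnegative function supported in an arc of measure $\varepsilon$. Put $F=e^{-G}$, fix an integer $N>\pi c\|1/F\|_\infty$, and let $\Psi=F^N$. Then (1) holds.

For (2) we first work in the universal unital $C^*$-algebra generated by such a pair $\omega,\beta$. Let $C$ be the closed unital algebra generated by $\omega$ and $\beta$, and $J$ the closed ideal of $C$ generated by $\omega$. Then $\mathbb{C}1+J$ is the closed unital algebra generated by all the elements $\beta^r\omega\beta^s$. For $0\leq t\leq1$ put
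$$O_t=e^{it\beta}\Big(F(\omega)+c\,\big(e^{-it\beta/N}-1\big)\Big)^N .$$
By von Neumann's inequality, $\|F(\omega)\|\leq1$ and $\|F(\omega)^{-1}\|\leq\|1/F\|_\infty$. The term added to $F(\omega)$ has norm at most $\pi c/N$. Hence $O_t$ is invertible in $C$, and
$$\|O_1-e^{i\beta}\Psi(\omega)\|\leq(1+\pi c/N)^N-1\leq e^{\pi c}-1<4c .$$
Modulo $J$ we have $F(\omega)\equiv c$, so $O_t\equiv e^{it\beta}(ce^{-it\beta/N})^N=c^N$, and then also $O_t^{-1}\equiv c^{-N}$. Thus $O_t$ is a path of invertible elements of the Banach algebra $\mathbb{C}1+J$, starting at $O_0=e^{-NG(\omega)}$. It follows that $(1-4c)O_1$ is a finite product of exponentials in this algebra. This element has norm less than $1$, and lies within $8c$ of $e^{i\beta}\Psi(\omega)$.

The required strict inequalities persist when we replace each exponent by a sufficiently close polynomial in the elements $\beta^r\omega\beta^s$. Let $d\geq1$ bound the indices $r,s$ which occur. The general case now follows by applying a $*$-homomorphism.
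\end{proof}

These two results already settle the classical case of $H^2_0$.

\begin{corollary}\label{ap}
Let $\Gamma$ be a dense subgroup of $\mathbb{R}$, given the discrete topology. Let $A$ be the weak* closed span of the characters $\chi_t$ with $t\in\Gamma$, $t\geq0$, in $L^\infty$ of the dual group. Then $H^2_0=[fA]_2$ for some $f\in A_0$.
\end{corollary}

\begin{proof}
Let $\Psi_n$ be the function given by Lemma \ref{absorb} for $\varepsilon=2^{-n}$. By approximating the argument of $\overline{\Psi_n}$, choose real trigonometric polynomials $P_n$ on the circle with $|P_n|\leq\pi$ and $\|1-\Psi_ne^{iP_n}\|_2\to0$. Choose $t_n>0$ in $\Gamma$ with $t_n\deg P_n\to0$, and put $g_n=\Psi_n(\chi_{t_n})$ and $\beta_n=P_n(\chi_{t_n})$. Since $\chi_{t_n}$ is uniformly distributed on the circle, $\|1-g_ne^{i\beta_n}\|_2\to0$. Also, for fixed $t>0$ and $r$, we have $\beta_n^r\chi_t\in A$ for all large $n$.

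We apply Proposition \ref{crit} with $B=A$, $\cK=A_0$ and $\cG_j=\{g_n:n\geq j\}$. We have $g_n-\Psi_n(0)\in A_0$. For $t>0$ the norm distance from $e^{i\beta_n}\chi_t$ to $A$ tends to zero, while $g_ne^{i\beta_n}\chi_t\to\chi_t$ in $L^2$. So (a) holds.

Now fix $n$. For all large $n'$, Lemma \ref{absorb} applies to $\omega=\chi_{t_n}$ and $\beta=\beta_{n'}$. It yields a contraction $o$, invertible in $A$, with
$$\|g_n-g_{n'}o\|_2\leq2^{-n}+\|1-g_{n'}e^{i\beta_{n'}}\|_2 .$$
So (b) holds. Hence $A_0=[fA]_*$ for some $f$, and $H^2_0=[fA]_2$.
\end{proof}

\section{Invariant subspaces of weak* Dirichlet algebras}

In this section $M$ is commutative with separable predual, $A$ is maximal subdiagonal, and we write $\int$ for $\varphi$. A \emph{module} will mean a weak* closed $A$-submodule of $M$, and $\dist_p$ denotes distance in $L^p$. There are now no characters to work with, so both the approximate generators and the meaning of ``slowly varying'' have to be extracted from the module itself.

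We use two standard facts. The first is the decomposition $L^2=H^2\oplus\overline{H^2_0}$, which is immediate from the definition. The second is Arveson's factorisation theorem: every positive invertible element of $M_n(M)$ equals $O^*O$ for some $O$ which is invertible in $M_n(A)$. This is \cite[Theorem 4.2.1]{AIOA}, whose maximality hypothesis is automatic by \cite{Exel}. We need it for $n=1,2$.

The next two results are forms of the classical Hoffman--Wermer truncation (see \cite{Gam}). We include proofs because we need the precise statements.

\begin{lemma}\label{cut}
For each $0\leq r\in L^1$ there is $e\in A$, nonzero almost everywhere, such that $\operatorname{Re}e\geq(1+r)|e|^2$ and $\|1-e\|_2^2\leq\|r\|_1$. In particular $|e|\leq(1+r)^{-1}$.
\end{lemma}

\begin{proof}
Put $w=1+r$ and $w_n=\min(w,n)$. Choose $b_n$ invertible in $A$ with $|b_n|=1+w_n/n^2$. After multiplying by a unitary of $\cD$ we may assume that $\cE(b_n)\geq0$. Since $\|b_n^{-1}\|<1$, we have $1<\cE(b_n)\leq1+\cE(w)/n^2$, and $e_n=n^{-2}(1-b_n^{-1})^{-1}$ belongs to $A$. Moreover
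$$\operatorname{Re}\frac1{e_n}\geq\frac{w_n}{|b_n|}\geq\frac{n}{n+1}w_n=:v_n,
\qquad
\cE(e_n)=\frac{\cE(b_n)}{n^2(\cE(b_n)-1)}\geq\frac1{\cE(w)} .$$
The condition $\operatorname{Re}e\geq v_n|e|^2$ says that $|2v_ne-1|\leq1$, so it defines a weak* compact set. As $v_n\uparrow w$, a weak* cluster point $e$ of $(e_n)$ satisfies $\operatorname{Re}e\geq w|e|^2$ and $\cE(e)\geq1/\cE(w)$. Hence
$$\|1-e\|_2^2\leq1-\textstyle\int e\leq1-(\int w)^{-1}\leq\|r\|_1.$$
Finally $(1-e)^n$ converges boundedly to the indicator $z$ of $\{e=0\}$. So $z\in\cD$ and $z\cE(e)=\cE(ze)=0$, which forces $z=0$.
\end{proof}

\begin{corollary}\label{bdd}
\begin{itemize}
\item[(1)] If $\cK$ is a module and $x\in M$ is a contraction with $\dist_1(x,\cK)<\eta\leq1$, then $\|x-y\|_1\leq2\sqrt\eta$ for some contraction $y\in\cK$. In particular $[\cK]_1\cap M=\cK$.
\item[(2)] If $K$ is an invariant subspace of $L^p$ with $0<p<\infty$, then $K\cap M$ is a module, and it is dense in $K$.
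\end{itemize}
\end{corollary}

\begin{proof}
(1) Take $\xi\in\cK$ with $\|x-\xi\|_1<\eta$, apply Lemma \ref{cut} to $r=|x-\xi|$, and put $y=e\xi$.

(2) The unit ball of $K\cap M$ is convex and closed in $L^2$, hence weak* closed. So $K\cap M$ is weak* closed by the Krein--Smulian theorem. Given $\xi\in K$, let $e_n$ correspond to $r=|\xi|^p/n$. For an integer $N\geq1/p$ the functions $e_n^N\xi$ are bounded, and they converge to $\xi$ in $L^p$.
\end{proof}

We first treat the modules which are algebras containing $A$. Part (1) of the next lemma is close to the theory of such superalgebras in \cite{KK}. The weight in part (2) is modelled on Bram's construction of cyclic vectors for normal operators \cite{Bram}.

\begin{lemma}\label{super}
Let $B$ be a weak* closed subalgebra of $M$ containing $A$.
\begin{itemize}
\item[(1)] Every nonnegative $r\in[B]_1$ is affiliated with $B\cap B^*$.
\item[(2)] There is a contraction $W\in B$ with $B=[WA]_*$.
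\end{itemize}
\end{lemma}

\begin{proof}
(1) With $e$ as in Lemma \ref{cut}, the function $t=(1+r)e$ lies in $[B]_1\cap M=B$, and $|1-t|^2\leq1-|t|^2<1$ almost everywhere. So the elements
$$e\sum_{j=0}^{n-1}(1-t)^j=\frac{1-(1-t)^n}{1+r}$$
of $B$ converge boundedly to $(1+r)^{-1}$.

(2) Let $\xi\in[B]_2\ominus H^2$. Then $\bar\xi\in H^2$, so $|\xi+\lambda|^2\in[B]_1$ for all scalars $\lambda$. By (1), $\xi$ is affiliated with $B\cap B^*$. Let $(\xi_n)$ be a dense sequence in $[B]_2\ominus H^2$ in which each term recurs infinitely often.

The distribution of $\bar\xi_n$ is carried, up to measure $2^{-n}$, by finitely many disjoint closed squares of diameter less than $1/(2n)$. By Runge's theorem there is therefore a polynomial $P_n$ such that $r_n=|P_n(\bar\xi_n)-\xi_n|$ is at most $1/n$ outside a set of measure $2^{-n}$. Put
$$W=\inf_n\,\min\{1,(nr_n)^{-1}\}.$$
Then $W\in B\cap B^*$, and $W>0$ almost everywhere by the Borel--Cantelli lemma. Hence $[WB]_2=[B]_2$.

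The function $WP_n(\bar\xi_n)$ is uniformly within $1/n$ of $W\xi_n$, so it lies in $L^2$. It even lies in $[WA]_2$. Indeed let $e_i$ be given by Lemma \ref{cut} for $r=|\xi_n|/i$. Then $e_i\bar\xi_n\in H^2\cap M=A$, so $e_i^{\deg P_n}P_n(\bar\xi_n)\in A$, and we may multiply by $W$ and let $i\to\infty$. It follows that $[WA]_2$ contains every $W\xi_n$, as well as $WH^2$. Thus $[WA]_2=[B]_2$, and Corollary \ref{bdd}(1) completes the proof.
\end{proof}

To a module $\cK$ we now associate
$$B=\{x\in M:x\cK\subset\cK\},\qquad\cK^{-1}=\{y\in M:y\cK\subset B\},\qquad T=[\cK\cK^{-1}]_* .$$
Then $B$ is a weak* closed algebra containing $A$, and $T$ is an ideal of $B$. The elements of $T$ will play the part of the characters $\chi_t$ with $t>0$.

\begin{lemma}\label{trace}
For every module $\cK$ we have $[T\cK]_*=\cK$ and $[TT]_*=T$.
\end{lemma}

\begin{proof}
Let $Y=\{y\in M:\int y\cK=0\}$. The elements of $\cK Y$ annihilate $A$, so they lie in $H^2_0\cap M\subset A$. Hence $I=[\cK Y]_*$ is contained in $T$. By Corollary \ref{bdd}(2), $Y$ is dense in the preannihilator of $\cK$. Thus $B=\{x\in M:\int xI=0\}$. Consequently every bounded function which annihilates $B$ lies in $[I]_1\cap M=I\subset T$.

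Let $\xi\in[\cK]_2\ominus[T\cK]_2$. For $\eta\in[\cK]_2$ the function $\bar\xi\eta$ annihilates $T$, so $\bar\xi\eta\in[B]_1$ by the Hahn--Banach theorem. Taking $\eta=\xi$ and using Lemma \ref{super}(1), we see that the indicator $q$ of $\{|\xi|\leq n\}$ is in $B$. By Corollary \ref{bdd}(1), $q\xi\in\cK$ and $q\bar\xi\in\cK^{-1}$. So $q|\xi|^2\xi\in T\cK$, and therefore $\int q|\xi|^4=0$. As $n$ is arbitrary, $\xi=0$. Corollary \ref{bdd}(1) now gives the first equality. The second follows on multiplying by $\cK^{-1}$.
\end{proof}

Fix a free ultrafilter $\cU$ on $\mathbb{N}$, and let $M^\cU$ be the tracial ultrapower of $(M,\varphi)$. This is a commutative von Neumann algebra containing $M$. For a module $\cK$, let $\cK^\cU$ consist of the classes of bounded sequences in $\cK$. By Corollary \ref{bdd}(1), the class of $(x_n)$ is in $\cK^\cU$ exactly when $\lim_\cU\dist_1(x_n,\cK)=0$, and contractions in $\cK^\cU$ are represented by contractions in $\cK$. In particular $\cK^\cU$ is weak* closed.

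With $B$ and $T$ as above, the slowly varying functions will be those in
$$\cS=\{x\in M^\cU:xT\subset B^\cU\}.$$
We need three properties of this set.
\begin{itemize}
\item[(S1)] $\cS$ is a weak* closed algebra containing $B^\cU$. Indeed $xx'tt'=(xt)(x't')$, and $[TT]_*=T$.
\item[(S2)] If $u\in\cK^\cU$, $v\in M^\cU$ and $v\cK\subset B^\cU$, then $uv\in\cS$. Indeed $uvxy=(vx)(uy)\in B^\cU$ for $x\in\cK$ and $y\in\cK^{-1}$.
\item[(S3)] $\cS\cK\subset[\cK B^\cU]_*\subset\cK^\cU$. This holds because $\cK=[T\cK]_*$.
\end{itemize}

We can now show that approximate generators always exist. By the support of a module we mean the supremum of the support projections of its elements.

\begin{proposition}\label{approx}
Let $\cK$ be a module with support $q$. Then there is $u\in\cK^\cU$ with $|u|=q$ and $\bar u\cK\subset A^\cU$.
\end{proposition}

\begin{proof}
We first claim that for each finite set $X\subset\cK$ and $\delta>0$, there is $y\in\cK$ with $\dist_2(x,yA)<\delta$ for all $x\in X$. It is enough to treat two elements. For if $y$ works for all but one element $x$ of $X$, we may apply the two-element case to $y$ and $x$ with a sufficiently small tolerance.

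So let $X=\{x_1,x_2\}$. For the proof of the claim we may assume that $X$ generates $\cK$. Let $R$ be the row $(x_1,x_2)$, and write $R^*R+n^{-2}=O_n^*O_n$ with $O_n$ invertible in $M_2(A)$. The row $Z_n=RO_n^{-1}$ has entries in $\cK$, and
$$Z_nZ_n^*=\frac{RR^*}{RR^*+n^{-2}},\qquad\|Z_n^*R-O_n\|=n^{-2}\|O_n^{-1}\|\leq\frac1n .$$
Its entries therefore define $z_1,z_2\in\cK^\cU$ with $|z_1|^2+|z_2|^2=q$ and $\bar z_i\cK\subset A^\cU$. For all but countably many scalars $\lambda$, the element $z=z_1+\lambda z_2$ has support $q$. Fix such a $z$. By (S2) and (S1), $(|z|^2+\eta)^{-1}\in\cS$ for $\eta>0$. By (S3) it follows that
$$b_i=\bar z(|z|^2+\eta)^{-1}x_i\in\bar z\,[\cK B^\cU]_*\subset B^\cU .$$
For small $\eta$ we have $\|x_i-zb_i\|_2<\delta$ for $i=1,2$. Passing to representing sequences, we find $z'\in\cK$ with $\dist_2(x_i,z'B)<\delta$ for $i=1,2$. With $W$ as in Lemma \ref{super}, the element $y=z'W$ proves the claim.

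Return to a general $\cK$. Given $X$ and $\delta$, take $y$ as in the claim. Choose $o$ invertible in $A$ with $|o|^2=|y|^2+\eta^2$. Then $v=y/o$ is a contraction in $\cK$, with $|\bar vy-o|\leq\eta$ and $(1-|v|^2)|y|\leq\eta$. So for small $\eta$,
$$\dist_2(\bar vx,A)<\delta\quad\mbox{and}\quad\|(1-|v|^2)x\|_2<\delta\qquad(x\in X).$$
Let $X$ increase through a weak* dense sequence of $\cK$, and let $\delta\to0$. The resulting sequence of contractions $v$ represents the required $u$.
\end{proof}

All the ingredients of our main result are now in place.

\begin{theorem}\label{main}
Let $A$ be a maximal subdiagonal subalgebra of a commutative von Neumann algebra with separable predual, and let $0<p\leq\infty$. Then every invariant subspace $K$ of $L^p$ is of the form $K=[fA]_p$ for a single function $f\in K$ with $|f|\leq1$. One may arrange that the set $\{0<|f|<1\}$ has arbitrarily small measure.
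\end{theorem}

\begin{proof}
By Corollary \ref{bdd}(2) it is enough to find a weak* generator of the module $\cK=K\cap M$. The last assertion then follows on dividing this generator $f$ by an invertible element of $A$ of modulus $\max(|f|,\eta)$, with $\eta$ small. We may also assume that the support $q$ of $\cK$ is $1$, for if $f$ generates $\cK+(1-q)M$, then $qf$ generates $\cK$.

Let $B$, $T$ and $\cS$ be associated with $\cK$, and let $(x_i)$ be $L^2$-dense in the unit ball of $\cK$. Let $\cG_j$ be the set of contractions $g\in\cK$ such that
$$\|1-|g|^2\|_2<1/j\quad\mbox{and}\quad\dist_2(\bar gx_i,B)<1/j\quad\mbox{for all }i\leq j .$$
These sets are nonempty by Proposition \ref{approx}. Any sequence $g_j\in\cG_j$ represents a unitary $g\in\cK^\cU$ with $\bar g\cK\subset B^\cU$. For such a sequence and fixed $i$, Corollary \ref{bdd}(1) gives contractions $b_j\in B$ with $\|\bar g_jx_i-b_j\|_2\to0$. Then $\|x_i-g_jb_j\|_2\to0$, so condition (a) of Proposition \ref{crit} holds.

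To verify (b), fix $j$ and $\delta$. Let $\Psi$ be given by Lemma \ref{absorb} for some $\varepsilon<\min(\delta,j^{-2})$. By Lemma \ref{trace} the module $T$ has support $1$. Proposition \ref{approx}, applied to $T$, gives a unitary $w\in T^\cU$ with $\bar w\in\cS$. After multiplying $w$ by a unimodular scalar, we may assume that its distribution gives measure at most $\varepsilon$ to the exceptional arc of $\Psi$. Then $\|1-|\Psi(w)|^2\|_2<1/j$. By (S1) and (S3) we also have $\overline{\Psi(w)}\cK\subset\cK^\cU$. Passing to representing sequences, we obtain a contraction $\omega\in T$ and elements $x_i'\in\cK$ with
\begin{equation}\label{om}
\|1-|\Psi(\omega)|^2\|_2<1/j,\qquad\|\overline{\Psi(\omega)}x_i-x_i'\|_2<1/j\quad(i\leq j).
\end{equation}
We claim that for some $l$, all pairs $u,g'\in\cG_l$ satisfy the following two conditions:
\begin{itemize}
\item $u\Psi(\omega)\in\cG_j$;
\item $\|u\Psi(\omega)-g'o\|_2<\delta$ for some contraction $o$ invertible in $B$.
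\end{itemize}
This gives (b), with $g=u\Psi(\omega)$ for any $u\in\cG_l$.

Suppose instead that for every $l$ some pair $u_l,g_l'\in\cG_l$ fails. Let $u,g'\in\cK^\cU$ be the unitaries represented by these sequences. Since $\bar ux_i'\in B^\cU$, it follows from \eqref{om} that the first condition holds for $\cU$-almost all $l$.

By (S2), the unitary $\overline{g'}u$ and its adjoint both belong to $\cS$. By (S1) we may write $\overline{g'}u=e^{i\beta}$ with $\beta=\beta^*\in\cS$ and $\|\beta\|\leq\pi$. As $\omega\in T$, all the elements $\beta^r\omega$ lie in $B^\cU$. Since $B^\cU$ is commutative, Lemma \ref{absorb} provides $a\in B^\cU$ with
$$\|e^a\|<1\quad\mbox{and}\quad\|u\Psi(\omega)-g'e^a\|<\varepsilon .$$
The real part of $a$ is bounded above by a negative constant, so $\|1+a/C\|\leq1$ for large $C>0$. Represent $1+a/C$ by contractions $c_l\in B$. Then $o_l=\exp(C(c_l-1))$ is a contraction invertible in $B$, and $(o_l)$ represents $e^a$. So the second condition also holds for $\cU$-almost all $l$. This contradiction proves the claim.

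Proposition \ref{crit} now gives $\cK=[f_0B]_*$ for a contraction $f_0$. With $W$ as in Lemma \ref{super}, we conclude that $\cK=[f_0WA]_*$.
\end{proof}

\section{Invariant subspaces for type III$_1$ factors}

In this section $M$ is a type III$_1$ factor with separable predual, and $\varphi$ is any faithful normal state. We use Arveson's spectral subspaces \cite{Arv2}, with the convention that an element which is multiplied by $e^{irt}$ at time $t$ has spectrum $\{r\}$. Let $A$ be the algebra of those $x\in M$ whose spectrum for $\sigma_t^\varphi(x)=h^{it}xh^{-it}$ lies in $[0,\infty)$. By \cite{KT, LM}, $A$ is maximal subdiagonal, $\cD$ is the centraliser of $\varphi$, and $A_0$ is the weak* closure of the elements with compact spectrum in $(0,\infty)$.

For $k\in L^1(M)^+$ we write $s(k)$ for its support and put $p_\lambda(k)=1_{(\lambda,\infty)}(k)\in L$. Recall from \cite{Tp} that $\tau_L(p_\lambda(k))=tr(k)/\lambda$ for $\lambda>0$. We abbreviate $p_\lambda(h)$ to $p_\lambda$. For an invariant subspace $K$ of $L^2(M)$ we define
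$$q_\lambda(K)=\bigvee_{\xi\in K}\ell(\xi p_\lambda),\qquad\mathrm{m}(K)=\tau_L(q_1(K)),$$
where $\ell$ denotes the left support in $L$. We call $\mathrm{m}(K)$ the \emph{mass} of $K$.

We begin by describing the type 2 subspaces of finite mass. The next two results are versions of the known descriptions of invariant subspaces by spectral families and cocycles \cite{Arv2, Hel, LM, Sol}.

\begin{lemma}\label{tri}
Let $k_1,k_2\in L^1(M)^+$ and $\xi\in s(k_1)L^2(M)s(k_2)$. The spectrum of $\xi$ for the group $U_t\xi=k_1^{it}\xi k_2^{-it}$ lies in $[0,\infty)$ if and only if $(1-p_\lambda(k_1))\xi p_\lambda(k_2)=0$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
For bounded intervals $I,J$, the projections $Q_I=1_I(\log k_1)$ and $P_J=1_J(\log k_2)$ have finite trace. The singular value function of $\xi$ is $t^{-1/2}\|\xi\|_2$. So $\xi\mapsto Q_I\xi P_J$ is a bounded equivariant map into $Q_IL^1(L,\tau_L)P_J$. On the latter space the spectrum of the group lies in $\bar I-\bar J$.

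If $\xi$ has nonnegative spectrum, it follows that $Q_I\xi P_J=0$ whenever $\sup I<\inf J$. This gives the stated condition. Conversely, assume the condition. Let $r>0$, and let $U_F=\int F(t)U_t\,dt$, where $F$ is integrable and the multiplier $\int F(t)e^{ist}dt$ has compact support in $(-\infty,-r)$. Let $I$ and $J$ run through the intervals $(nr,nr+r]$, $n\in\mathbb{Z}$. Each block $Q_I\xi P_J$ is either zero or has spectrum in $[-r,\infty)$. So all blocks of $U_F\xi$ vanish, and $U_F\xi=0$.
\end{proof}

Taking $\xi=ah^{1/2}$, we see in particular that
\begin{equation}\label{nest}
ap_\lambda=p_\lambda ap_\lambda\qquad(a\in A,\ \lambda>0).
\end{equation}
For $k\in L^1(M)^+$, let $K_k$ and $K_k^+$ be the spectral subspaces for $(0,\infty)$ and $[0,\infty)$ respectively of the unitary group $\xi\mapsto k^{it}\xi h^{-it}$ on $s(k)L^2(M)$.

\begin{proposition}\label{form}
If $K$ is a type 2 invariant subspace of finite mass, then $K=K_k$ for some $k\in L^1(M)^+$ with $tr(k)=\mathrm{m}(K)$.
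\end{proposition}

\begin{proof}
The projections $q_\lambda=q_\lambda(K)$ decrease with $\lambda$, and $\theta_s(q_\lambda)=q_{e^s\lambda}$. Hence $\tau_L(q_\lambda)=\mathrm{m}(K)/\lambda$. It follows that $q_\lambda=1_{(\lambda,\infty)}(k)$ for a positive measurable operator $k$ with $\theta_s(k)=e^{-s}k$. Thus $k\in L^1(M)^+$ and $tr(k)=\mathrm{m}(K)$. By Lemma \ref{tri}, $K\subset K_k^+$, and so $K=[KA_0]_2\subset K_k$.

Let $\eta\in K_k^+\ominus K$ and $\xi\in K$, so that $\eta^*\xi$ annihilates $A$. Any $x\in M$ which annihilates $Ah$ satisfies $x^*h^{1/2}\perp H^2$, and hence lies in $A$. By the Hahn--Banach theorem, $\eta^*\xi\in[Ah]_1$. Now \eqref{nest} gives $(1-p_\lambda)\eta^*\xi p_\lambda=0$. As $\xi$ is arbitrary, $(1-p_\lambda)\eta^*q_\lambda=0$. By Lemma \ref{tri} applied to $\eta^*$, the spectrum of $\eta$ lies in $(-\infty,0]$. Therefore $\eta\perp K_k$, which proves that $K_k\subset K$.
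\end{proof}

To construct generators we use the theorem of Connes and St{\o}rmer \cite{CS} that any two normal states of $M$ are approximately unitarily equivalent in norm. Together with the Powers--St{\o}rmer inequality, it shows that for each $k\in L^1(M)^+$ with $tr(k)=1$ there are unitaries $u_n\in M$ with $\|k^{1/2}u_n-u_nh^{1/2}\|_2\to0$. The following standard smoothing turns estimates of this kind into exact spectral conditions.

\begin{lemma}\label{smooth}
Let $k\in L^1(M)^+$ have support $1$, let $s>0$, and let $(x_n)$ be a bounded sequence in $M$ with $\|k^{1/2}x_n-x_nh^{1/2}\|_2\to0$. Then there are $x_n'\in M$ with $\|x_n'\|\leq\|x_n\|$, whose spectra for $x\mapsto k^{it}xh^{-it}$ lie in $[-s,s]$, such that
$$\|k^{1/2}(x_n-x_n')\|_2+\|(x_n-x_n')h^{1/2}\|_2\to0 .$$
If $k=h$ and $x_n$ is selfadjoint, then so is $x_n'$.
\end{lemma}

\begin{proof}
Put $x_n'=\int\kappa(t)k^{it}x_nh^{-it}dt$, where $\kappa$ is the Fej\'er kernel with $\hat\kappa(r)=(1-|r|/s)_+$. Let $\Delta$ be the relative modular operator, so that $\Delta^{1/2}xh^{1/2}=k^{1/2}x$. Then $x_n'h^{1/2}=\hat\kappa(\log\Delta)x_nh^{1/2}$. It remains to note that $(1+t^{1/2})(1-\hat\kappa(\log t))\leq C_s|1-t^{1/2}|$ for all $t>0$.
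\end{proof}

Call a bounded sequence $(x_n)$ in $M$ \emph{slow} if $\|h^{1/2}x_n-x_nh^{1/2}\|_2\to0$. Slow sequences form a unital $C^*$-algebra on which $\lim_\cU\varphi(x_n)$ is a trace. Let $\mathcal{N}$ be its quotient by the ideal of sequences with $\lim_\cU\|x_n\|_\varphi=0$. The induced trace on $\mathcal{N}$ is faithful.

\begin{lemma}\label{fast}
There are numbers $s_n\downarrow0$ and a slow sequence of contractions $\omega_n$ such that $\|\omega_n\|_\varphi\to1$ and the $\sigma^\varphi$-spectrum of $\omega_n$ lies in $[s_n,3s_n]$.
\end{lemma}

\begin{proof}
Fix $s>0$ and a nonunitary isometry $v\in M$. Put $k=e^{-2s}vhv^*+k'$, where $k'\geq0$ is supported by $1-vv^*$ and is chosen so that $tr(k)=1$. Then $k^{1/2}v=e^{-s}vh^{1/2}$. If $u_i$ are the Connes--St{\o}rmer unitaries for $k$, the coisometries $y_i=v^*u_i$ therefore satisfy
$$\|e^{-s}h^{1/2}y_i-y_ih^{1/2}\|_2\to0 .$$
Lemma \ref{smooth}, with $e^{-2s}h$ in place of $k$, yields contractions $y_i'$ with $\sigma^\varphi$-spectrum in $[s,3s]$. They satisfy $\|y_i'\|_\varphi\to1$ and $\|h^{1/2}y_i'-y_i'h^{1/2}\|_2\to1-e^{-s}$. Now let $s\to0$, taking $i$ large for each $s$.
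\end{proof}

\begin{proposition}\label{state}
If $k$ is the density of a faithful normal state $\psi$, then $K_k$ has a single generator.
\end{proposition}

\begin{proof}
Put $\gamma_t(x)=k^{it}xh^{-it}$ for $x\in M$. Let $\cK$ be the weak* closure of the elements whose $\gamma$-spectrum lies in $[s,\infty)$ for some $s>0$. This is a right $A$-module with $[\cK h^{1/2}]_2=K_k$. If $\cK=[fA]_*$, then $K_k=[fH^2]_2=[fh^{1/2}A]_2$. So it is enough to verify the hypotheses of Proposition \ref{crit} with $B=A$ and $\rho=\psi$.

Let $\cV_j$ be the nonempty set of unitaries $u\in M$ with $\|k^{1/2}u-uh^{1/2}\|_2<1/j$. Note that
\begin{equation}\label{move}
\|uy\|_\psi\leq\|y\|_\varphi+\|y\|/j\qquad(u\in\cV_j,\ y\in M).
\end{equation}
Let $\cG_j$ consist of those $u\in\cV_j$ for which $\|u-y\|_\psi<1/j$ for some $y\in\cK$ with $\|y\|\leq2$.

The first half of (a) holds by definition. For the second, let $g_j\in\cG_j$, and let $x$ have $\gamma$-spectrum in $[s,\infty)$ with $s>0$. Let $g_j'$ be obtained from $g_j$ by Lemma \ref{smooth}. Then $b_j=(g_j')^*x$ lies in $A$. By \eqref{move}, $\|x-g_jb_j\|_\psi=\|g_j(g_j-g_j')^*x\|_\psi\to0$.

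To verify (b), fix $j$ and $\delta$. Let $\Psi$ and $d$ be given by Lemma \ref{absorb} for some $\varepsilon$ with $4\sqrt\varepsilon<\min(\delta,1/j)$. The sequence of Lemma \ref{fast} represents a unitary $w\in\mathcal{N}$. After a rotation, its distribution gives measure at most $\varepsilon$ to the exceptional arc. If $b$ is a continuous argument of $\Psi$ on the circle, then $\|\Psi(w)-e^{ib(w)}\|_2\leq\sqrt\varepsilon$ in $\mathcal{N}$. Lift $b(w)$ to a slow selfadjoint sequence, exponentiate, and select a suitable index. This gives $s>0$, a contraction $\omega$ with $\sigma^\varphi$-spectrum in $[s,3s]$, and a unitary $v\in M$, such that
$$\|v-\Psi(\omega)\|_\varphi<2\sqrt\varepsilon,\qquad\|h^{1/2}v-vh^{1/2}\|_2<1/(2j).$$
As in the proof of Theorem \ref{main}, it suffices to prove the following for arbitrary sequences $u_l,g_l'\in\cV_l$. For $\cU$-almost all $l$ we have $u_lv\in\cG_j$, and $\|u_lv-g_l'o_l\|_\psi<\delta$ for some contraction $o_l$ invertible in $A$.

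Clearly $u_lv\in\cV_j$ for $l\geq2j$. Use Lemma \ref{smooth} to approximate $u_l$ by contractions $u_l'$ with $\gamma$-spectrum in $[-s/2,s/2]$. Then $y_l=u_l'(\Psi(\omega)-\Psi(0))$ lies in $\cK$ and has norm at most $2$. By \eqref{move},
$$\limsup_l\|u_lv-y_l\|_\psi\leq2\sqrt\varepsilon+\varepsilon<1/j .$$
So $u_lv\in\cG_j$ for large $l$.

The unitaries $z_l=(g_l')^*u_l$ form a slow sequence. By continuous functional calculus, its class in $\mathcal{N}$ is within $\varepsilon$ in the $2$-norm of $e^{i\beta}$, for some selfadjoint $\beta\in\mathcal{N}$ with $\|\beta\|\leq\pi$. By Lemma \ref{smooth} we may represent $\beta$ by selfadjoint elements $\beta_l$ of norm at most $\pi$, with $\sigma^\varphi$-spectrum in $[-s/(2d),s/(2d)]$. Then $\beta_l^r\omega\beta_l^{r'}\in A$ for $0\leq r,r'\leq d$. Lemma \ref{absorb} gives contractions $o_l$, invertible in $A$, with $\|o_l-e^{i\beta_l}\Psi(\omega)\|<\varepsilon$. Finally
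$$u_lv-g_l'o_l=u_l(v-\Psi(\omega))+g_l'(z_l-e^{i\beta_l})\Psi(\omega)+g_l'(e^{i\beta_l}\Psi(\omega)-o_l),$$
so \eqref{move} gives $\lim_\cU\|u_lv-g_l'o_l\|_\psi\leq2\sqrt\varepsilon+2\varepsilon<\delta$.
\end{proof}

Combining these results with the Beurling theorem of \cite{Lab}, we obtain the exact number of generators.

\begin{theorem}\label{three}
Let $M$ be a type III$_1$ factor with separable predual, $\varphi$ a faithful normal state, and $A$ the algebra of elements with nonnegative spectrum for $\sigma^\varphi$. Let $K$ be an invariant subspace of $L^2(M)$, and let $n\geq1$ be an integer. Suppose either that $K$ is type 2, or that the centraliser of $\varphi$ is $\mathbb{C}1$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $K$ is generated by $n$ of its elements;
\item[(ii)] $\mathrm{m}(K)\leq n$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that $\xi_1,\dots,\xi_n$ generate $K$, and put $q=\bigvee_i\ell(\xi_ip_1)$. By \eqref{nest}, $(1-q)\xi_iap_1=0$ for all $a\in A$. Hence $(1-q)\xi p_1=0$ for all $\xi\in K$, and $\mathrm{m}(K)\leq\tau_L(q)\leq n\tau_L(p_1)=n$.

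Conversely, suppose first that $K\neq0$ is type 2 and $\mathrm{m}(K)\leq n$. By Proposition \ref{form}, $K=K_k$ with $0<tr(k)\leq n$. Give the type III$_1$ factor $M_n(M)$ the state with density $\frac1n(1\otimes h)$, whose analytic algebra is $M_n(A)$. All nonzero projections of this factor are equivalent. So we can choose a partial isometry $v\in M_n(M)$ with $v^*v=e_{11}\otimes s(k)$, such that $vv^*=1$ exactly when $tr(k)=n$. There is then a faithful normal state with density
$$\tilde k=\tfrac1nv(e_{11}\otimes k)v^*+k',\qquad k'\geq0,\quad s(k')=1-vv^* .$$
By Proposition \ref{state}, $K_{\tilde k}$ has a single generator $\Xi$ over $M_n(A)$. Left multiplication by $v^*$ intertwines the relevant unitary groups. It therefore maps $K_{\tilde k}$ onto the matrices whose first row has entries in $K_k$ and whose other rows vanish. The $n$ entries in the first row of $v^*\Xi$ thus generate $K$.

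Finally let $\cD=\mathbb{C}1$, and let $K$ be any invariant subspace with $\mathrm{m}(K)\leq n$. By the structure theorem of \cite[\S 2]{Lab}, $K$ is the column sum of a type 2 subspace $K_2$ and of subspaces $u_iH^2$ ($i\in I$), where the $u_i$ are nonzero partial isometries with $u_i^*u_i\in\cD$. Here the $u_i$ are therefore isometries. The summands of a column sum have orthogonal left supports, and $q_1(u_iH^2)=u_ip_1u_i^*$. Hence $\mathrm{m}(K)=\mathrm{m}(K_2)+|I|$. If $|I|=n$, then $K_2$ has mass zero and so vanishes. Otherwise $K_2$ has $n-|I|$ generators by the previous paragraph. Adjoining the vectors $u_ih^{1/2}$ gives $n$ generators of $K$.
\end{proof}

\begin{remark}
Every type III$_1$ factor with separable predual has faithful normal states with trivial centraliser \cite{MV}. Moreover, for every $\varphi$ each finite number of generators occurs among the type 2 subspaces. Indeed the elements $\omega_n\in A_0$ of Lemma \ref{fast} satisfy $\omega_n^*\omega_n\to1$ strongly. If $x$ has compact spectrum in $(0,\infty)$, then $x\omega_n^*\in A_0$ for large $n$, and $h^{1/2}x\omega_n^*\omega_n\to h^{1/2}x$. So $H^2_0$ is type 2. Its mass is $1$, by \eqref{nest} and the estimate $\mathrm{m}(H^2_0)\geq\tau_L(\omega_np_1\omega_n^*)\to1$. Thus $H^2_0$ is singly generated, while for isometries $u_1,\dots,u_n$ with orthogonal ranges the type 2 subspace $u_1H^2_0+\dots+u_nH^2_0$ needs exactly $n$ generators. In particular $L^2(M)$ has infinite mass and is not finitely generated, in contrast with Theorem \ref{main}.
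\end{remark}

\end{document}
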